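\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Mf}{\mathcal M}
\newcommand{\Disc}{\mathcal D}
\newcommand{\D}{\mathrm D}
\newcommand{\dz}{\mathrm dz}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{vol}

\title{{\sc Ricci flow uniformises every surface}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the instantaneously complete Ricci flow of an arbitrary Riemannian surface converges smoothly locally, after rescaling, to a complete metric of constant curvature. For every plane of finite area we prove that the singularity is modelled on the cigar soliton, and we determine the rate of blow-up. In the hyperbolic case we characterise uniform convergence and obtain its optimal rate.
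\end{abstract}

\section{Introduction}

A Ricci flow on a surface is a smooth family of metrics satisfying
\[ \frac{\partial}{\partial t}g(t)=-2K[g(t)]\,g(t), \]
where $K$ is the Gaussian curvature. It is \textbf{instantaneously complete} if $g(t)$ is complete whenever $t>0$. Our surfaces are connected and have no boundary. Within this class, existence and uniqueness are fully understood.

\begin{thm}{\rm(Giesen--Topping \cite{GT11}, Topping \cite{Top15}.)}\label{thm:exist}
Every smooth Riemannian surface $(\Mf,g_0)$ is the initial value of a unique instantaneously complete Ricci flow $(g(t))_{t\in[0,T)}$ with $T$ maximal. It lies above every conformal Ricci flow, complete or not, that starts below $g_0$.

We have $T=\infty$ unless $\Mf$ is conformally $\mathcal S^2$, $\R P^2$ or $\C$. In the last case $4\pi T=\Vol_{g_0}\C$, and if this is finite then $\Vol_{g(t)}\C=4\pi(T-t)$.
\end{thm}

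The behaviour as $t\nearrow T$ is known for all initial metrics in two situations.

\begin{thm}{\rm(Hamilton \cite{Ham88}, Chow \cite{Cho91}, Giesen--Topping \cite{GT11}.)}\label{thm:known}
\begin{compactenum}[(i)]
\item If $\Mf$ is closed, then the flow, rescaled to have unit area, converges smoothly to a metric of constant curvature.
\item If $g_0$ is conformal to a complete metric $H$ of curvature $-1$, then $\frac1{2t}g(t)\to H$ smoothly locally. If moreover $g_0\le CH$ for some $C$, then $\|\frac1{2t}g(t)-H\|_{C^k(\Mf,H)}=O(t^{\eta-1})$ for all $k$ and all $\eta\in(0,1)$.
\end{compactenum}
\end{thm}

The main theorem of \cite{GT11} leaves open the asymptotics on the noncompact surfaces covered by $\C$, namely the plane, the cylinder and the M\"obius strip. We settle these cases, and we put the second half of (ii) into its optimal form.

\begin{thm}{\rm(Main theorem.)}\label{thm:main}
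Let $(\Mf,g_0)$ be any smooth Riemannian surface and let $g(t)$ be the flow of Theorem \ref{thm:exist}. Then there are numbers $\lambda(t)>0$ and a complete conformal metric $g_\infty$ of constant curvature such that
\[ \frac1{\lambda(t)}\,g(t)\longrightarrow g_\infty\qquad\text{smoothly locally as }t\nearrow T. \]
Furthermore:
\begin{compactenum}[(i)]
\item Suppose that the universal cover is $\C$, and write the lifted flow as $u|\dz|^2$. Then $g_\infty$ is flat and one can take $\lambda(t)=u(0,t)$. If $T=\infty$, and $R(t)$ is the radius of the disc about $0$ of initial area $2\pi t$, then
\[ |\D^k\log u(z,t)|\le C_k\,R(t)^{-k}\qquad\text{for }|z|\le\tfrac12R(t),\ k\ge1, \]
where the $C_k$ are universal.
\item Suppose that $g_0$ is conformal to a complete metric $H$ of curvature $-1$. Then the following are equivalent:
\begin{compactenum}[(a)]
\item the hyperbolic unit balls in the universal cover have uniformly bounded area with respect to the lift of $g_0$;
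\item $\|\frac1{2t}g(t)-H\|_{C^0(\Mf,H)}\to0$ as $t\to\infty$;
\item $\|\frac1{2t}g(t)-H\|_{C^k(\Mf,H)}=O(1/t)$ for every $k$.
\end{compactenum}
\end{compactenum}
\end{thm}

The flow $(1+2t)H$ shows that the rate in (c) cannot be improved.

No diffeomorphisms are involved in this convergence. On a plane of finite area, a fixed compact set shrinks faster than the curvature scale, so the flat limit does not show the singularity. We can describe the singularity completely as well.

Let $g_0$ be a smooth conformal metric on $\C$ of area $4\pi T<\infty$, with flow $g(t)=u|\dz|^2$. Let $\hat g(t)=\hat u|\dz|^2$ be the instantaneously complete flow on $\C\setminus\{0\}$ that starts at the restriction of $g_0$. This second flow is immortal, so it is smooth across time $T$. For $t$ close to $T$ define $r(t)$ and $w(t)$ by
\begin{equation}\label{eq:rw}
\Vol_{\hat g(t)}\{|z|>r(t)\}=4\pi(T-t),\qquad
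w(t)=\frac{r(t)^2}{2\pi}\int_0^{2\pi}\hat u\bigl(r(t)e^{i\theta},t\bigr)\,d\theta .
\end{equation}

\begin{thm}\label{thm:cigar}
In this setting, as $t\nearrow T$, we have $r=r(t)\to\infty$, $w=w(t)\to0$, and:
\begin{compactenum}[(i)]
\item the rescaled flows converge smoothly locally on $\C\times\R$ to the cigar soliton,
\[ \frac{r^2}{w}\,u(r\zeta,t+w\tau)\longrightarrow\frac1{|\zeta|^2+e^{4\tau}}; \]
\item uniformly on $\C$,
\[ u(z,t)=\frac{1+o(1)}{|z|^2+r^2}\cdot
\begin{cases} w&\text{if }|z|\le r,\\ |z|^2\hat u(z,t)&\text{if }|z|\ge r;\end{cases} \]
\item $K_{\max}(t):=\sup_\C K[g(t)]=(2+o(1))/w(t)$.
\end{compactenum}
\end{thm}

Thus every finite-time singularity of the flow of Theorem \ref{thm:exist} is modelled on the round $\mathcal S^2$, the round $\R P^2$ or the cigar. The formula in (iii) gives sharp information about the possible rates.

\begin{cor}\label{cor:rate}
In the setting of Theorem \ref{thm:cigar}:
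\begin{compactenum}[(i)]
\item $\liminf_{t\nearrow T}(T-t)^2K_{\max}(t)\ge T$;
\item $(T-t)^2K_{\max}(t)\to T$ if and only if $\Vol_{g_0}\{|z|>\varrho\}=o(1/\log\varrho)$ as $\varrho\to\infty$;
\item for every continuous $\omega:[0,T)\to(0,\infty)$ there is a $g_0$ of area $4\pi T$ for which $\limsup_{t\nearrow T}K_{\max}(t)/\omega(t)=\infty$.
\end{compactenum}
\end{cor}

The closest earlier results that we know of are the following.
\begin{itemize}
\item On planes of infinite area, Wu \cite{Wu93} proved subsequential convergence modulo diffeomorphisms for complete initial metrics with bounded curvature and a gradient bound on the conformal factor. Isenberg--Javaheri \cite{IJ09} obtained a flat limit when the curvature and $\log u(\cdot,0)$ are bounded. Theorem \ref{thm:main} has no such hypotheses. We do not classify the limits modulo diffeomorphisms when $T=\infty$. These depend on $g_0$, as the flat plane and the cigar already show.
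\item On planes of finite area, the cigar was predicted by King \cite{Kin93}. It was established by Daskalopoulos--del Pino \cite{DdP07} for a class of rotationally symmetric data, by Daskalopoulos--Sesum \cite{DS10} for compactly supported data, and by Hui \cite{Hui12} for data that are symmetric and monotone near infinity and satisfy decay and curvature conditions. In all these cases $K_{\max}$ is comparable to $(T-t)^{-2}$, by estimates of Daskalopoulos--Hamilton \cite{DH04}. Theorem \ref{thm:cigar} assumes only that the area is finite, and Corollary \ref{cor:rate} shows that this rate then need not hold.
\item Topping--Yin \cite{TY24,TY23} extended Theorem \ref{thm:exist} to initial data that are nonatomic Radon measures. Our results apply to those flows once they are restarted at a positive time.
\end{itemize}

Our main tool is an a priori estimate. Topping--Yin \cite{TY17} showed that the initial area of a disc controls $u$ from above at later times (Theorem \ref{thm:TY}). Area cannot control $u$ from below, but for complete flows it turns out to control all the derivatives of $\log u$.

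\begin{thm}\label{thm:smooth}
Let $(u|\dz|^2)_{t\in[0,T)}$ be an instantaneously complete Ricci flow on $\C$, and let $\delta>0$. If $t\in(0,T)$ and
\[ (1+\delta)\int_{|z-a|<R}u(z,0)\le4\pi t, \]
then $|\D^k\log u(a,t)|\le C(k,\delta)\,R^{-k}$ for every $k\ge1$.
\end{thm}

The constant $4\pi$ cannot be increased. Indeed, for the cigars $u=\eps/(|z|^2+e^{4(t-1)/\eps})$, the initial area of the unit disc tends to $4\pi$ as $\eps\searrow0$, whereas $\Delta\log u(0,t)\to-\infty$ for each $t<1$.

In Section \ref{sect:smooth} we prove Theorem \ref{thm:smooth}. The proof uses reflection in circles, as in the method of moving spheres \cite{LZ95}. Reflection was applied to Ricci flow on $\mathcal S^2$ by Bartz--Struwe--Ye \cite{BSY94}, and reflection in lines is used for special data in \cite{DS10,Hui12}. Section \ref{sect:ext} proves Theorem \ref{thm:cigar} and Corollary \ref{cor:rate}. There we compare $g$ with $\hat g$ by means of a potential, of the kind used in \cite{TY23}, and identify the limit by the classification in \cite{DS06}. Section \ref{sect:conv} treats the hyperbolic case, which is a fairly direct consequence of \cite{TY17}, and completes the proof of the main theorem. Quoted results and elementary lemmas are collected in the appendix.

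\subsection*{The equation for the conformal factor}

For $g=u|\dz|^2$ the Ricci flow becomes
\begin{equation}\label{eq:lfd}
u_t=\Delta\log u=-2Ku .
\end{equation}
An instantaneously complete flow has $K\ge-\frac1{2t}$, by Chen \cite{Che09} (see \cite[Appendix B]{GT11}). Equivalently,
\begin{equation}\label{eq:chen}
\Delta\log u\le \frac ut,\qquad\text{that is, } \frac ut\text{ is nonincreasing in }t.
\end{equation}
We write $\D$ for the Euclidean derivative in space, $\Disc_r(a)$ for the disc of radius $r$ about $a$, and $\Disc_r=\Disc_r(0)$. The letters $c$ and $C$ denote positive constants that may change from line to line, and $f_1\asymp f_2$ means $cf_2\le f_1\le Cf_2$.

\section{A smoothing estimate on the plane}\label{sect:smooth}

In this section $(u|\dz|^2)_{t\in[0,T)}$ is an instantaneously complete Ricci flow on $\C$.

\subsection{Reflection in circles}

We first make the lower barrier of Theorem \ref{thm:GT}(i) quantitative.

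\begin{lemma}\label{lem:ext}
Let $t\in(0,T)$ and $0<m\le2t$. If $r^2u(\cdot,t)\ge m$ on $\partial\Disc_r(a)$, then $u(z,t)\ge mr^2|z-a|^{-4}$ for $|z-a|\ge r$.
\end{lemma}
\begin{proof}
Let $s=\log(|z-a|/r)$ and $h=m|z-a|^{-2}(1+s)^{-2}$. Then $\Delta\log h=2h/m\ge h/t$, so \eqref{eq:chen} gives $\Delta\log(h/u)\ge(h-u)/t$. Hence $\max\{\log(h/u),0\}$ is subharmonic on $\{s>0\}$. It vanishes at $s=0$, and it is bounded by Theorem \ref{thm:GT}(i). It is therefore at most $\eps s$ for every $\eps>0$, which gives $u\ge h$. Finally, $1+s\le e^s$.
\end{proof}

The next lemma says that a local gradient bound, once it holds, is never lost.

\begin{lemma}\label{lem:persist}
Suppose that at some time $t_1\in(0,T)$ we have $|\D\log u|\le2/r$ and $r^2u\le2t_1$ on $\Disc_{2r}(z_0)$. Then
\[ |\D\log u(z_0,t)|\le 2e/r\qquad\text{for all }t\in[t_1,T). \]
\end{lemma}
\begin{proof}
Take any $a$ with $|a-z_0|=r/e$. Put $z=a+re^{s+i\theta}$ and $v=|z-a|^2u$. Both $v$ and its reflection $v^*(s,\theta,t)=v(-2-s,\theta,t)$ solve \eqref{eq:lfd} in the variables $(s,\theta)$.

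We claim that $v^*\le v$ on $\{s\ge-1\}$ at time $t_1$. For $s\le0$ we have $\partial_s\log v\ge2-2e^s\ge0$, and this proves the claim for $-1\le s\le0$. Now set $m=e^{-2}r^2u(a,t_1)\le2t_1$. On $\overline{\Disc_r(a)}$ the gradient bound gives $m\le r^2u\le e^4m$. So for $s\ge0$, using Lemma \ref{lem:ext},
\[ v^*\le e^{-4-2s}\,e^4m=me^{-2s}\le v . \]

On each compact interval $[t_1,t_2]\subset(0,T)$ we have $v^*=O(e^{-2s})$ as $s\to\infty$, while $v\ge cs^{-2}$ for large $s$ by Theorem \ref{thm:GT}(i). Thus $v^*<v$ for all large $s$. Also $v^*=v$ at $s=-1$. The comparison principle on compact cylinders now shows that $v^*\le v$ on $\{s\ge-1\}$ for all $t\in[t_1,T)$.

It follows that $\partial_s\log v\ge0$ at $s=-1$. In other words, the derivative of $\log u$ at $z_0$ in the unit direction of $z_0-a$ is at least $-2e/r$. This direction was arbitrary.
\end{proof}

\subsection{Proof of Theorem \ref{thm:smooth}}

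By translating and rescaling space and time, we may assume that $a=0$, $R=1$ and that the time in question is $1$. Let $t_0=(1+\delta/2)/(1+\delta)\in(\frac12,1)$. Theorem \ref{thm:TY} gives $u\le C(\delta)$ on $\Disc_{1/2}\times[t_0,1]$. Replacing $u$ by $\mu^2u(\mu z,t)$ with $\mu=\mu(\delta)$ small, we may assume that
\[ u\le\eps\qquad\text{on }\Disc_4\times[t_0,1], \]
where $\eps=\eps(\delta)\in(0,1)$ is as small as the argument requires. It suffices to bound $\D^k\log u(0,1)$ for this rescaled flow. The constants below are universal.

\medskip\noindent\emph{Step 1: a time with little curvature.}
By \eqref{eq:chen}, the function $\nu=u/t-\Delta\log u=-t\,\partial_t(u/t)$ is nonnegative, and
\[ \int_{t_0}^1\int_{\Disc_4}\nu\ \frac{dt}t\le\int_{\Disc_4}\frac{u(\cdot,t_0)}{t_0}\le32\pi\eps . \]
So there is a time $t_*\in[t_0,\frac12(1+t_0)]$ at which $\int_{\Disc_4}\nu\le2\pi$.

Let $m\le\eps$ be the minimum of $u(\cdot,t_*)$ over $\overline{\Disc_1}$. By Lemma \ref{lem:ext}, $u(\cdot,t_*)\ge m(1+|z|^2)^{-2}$ on $\C$. Comparison with the shrinking sphere (Theorem \ref{thm:exist}) gives
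\begin{equation}\label{eq:sphere}
u(z,t_*+\tau)\ge(m-8\tau)(1+|z|^2)^{-2}\qquad\text{for }0\le\tau\le m/16 .
\end{equation}

\noindent\emph{Step 2: a matching upper bound.}
We follow Brezis--Merle \cite{BM91}. Let $G$ be the Dirichlet Green operator of $-\Delta$ on $\Disc_4$. At time $t_*$ write
\[ \log(u/m)=h+G\nu-G(u/t_*), \]
with $h$ harmonic. We have $G\nu\ge0$ and $0\le G(u/t_*)\le C$. The boundary values of $h$ show that $h\ge-C$. At the point of $\overline{\Disc_1}$ where $u=m$ we have $h\le C$. By Harnack's inequality, $h\le C$ on $\Disc_2$.

The kernel of $G$ is at most $\frac1{2\pi}\log\frac8{|z-z'|}$, and $\int_{\Disc_4}\nu\le2\pi$. Jensen's inequality therefore gives
\[ u(z,t_*)\le Cm\int_{\Disc_4}\frac{8}{|z-z'|}\,d\bar\nu(z')\qquad\text{on }\Disc_2, \]
where $\bar\nu$ is the probability measure proportional to $\nu$ (or any probability measure, if $\nu\equiv0$ on $\Disc_4$). Hence $\int_{\Disc_\varrho(y)}u(\cdot,t_*)\le Cm\varrho$ for $y\in\Disc_1$ and $\varrho\le1$.

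Fix a universal $\varrho$ for which this is at most $\pi m/16$. Theorem \ref{thm:TY}, applied from time $t_*$ with $\delta=1$, gives $u(y,t_*+\tau)\le Cm$ for $\tau\in[m/32,m/16]$. Together with \eqref{eq:sphere}, this shows that $u\asymp m$ on $\Disc_1$ during that interval. By Lemma \ref{lem:reg},
\[ |\D\log u|\le C\qquad\text{on }\Disc_{1/2}\text{ at time }t_1:=t_*+m/16 . \]

\noindent\emph{Step 3: reaching time $1$.}
Lemma \ref{lem:persist}, with a small universal $r$, now gives $|\D\log u|\le C$ on $\Disc_{1/4}\times[t_1,1]$. Fix a nonnegative $\phi\in C_c^\infty(\Disc_{1/4})$ of integral $1$, and put $I(t)=\int\phi u$. For $t\in[t_1,1]$ we have $u(\cdot,t)\asymp I(t)$ on $\Disc_{1/4}$, and
\[ |I'(t)|=\Bigl|\int\D\phi\cdot\D\log u\Bigr|\le C . \]
Hence $u\asymp I(1)$ on $\Disc_{1/4}\times[1-cI(1),1]$. This time interval lies in $[t_1,1]$, because $I(1)\le\eps$ and $t_1\le\frac12(1+t_0)+\eps$. A second application of Lemma \ref{lem:reg} completes the proof. \qed

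\section{Extinction on the plane}\label{sect:ext}

We now work in the setting of Theorem \ref{thm:cigar}, and constants may depend on $g_0$. Theorem \ref{thm:exist} gives $u\le\hat u$. Put $z=e^{s+i\theta}$. Then $v=|z|^2u$ and $\hat v=|z|^2\hat u$ solve \eqref{eq:lfd} in the variables $(s,\theta)$. With a bar denoting the mean over $\theta$, let
\[ V=\overline v,\qquad F=\overline{\log v},\qquad Y(s,t)=\int_s^\infty V,\qquad A(s,t)=\int_{-\infty}^sV=2(T-t)-Y(s,t). \]
Define $\hat V$, $\hat F$ and $\hat Y$ from $\hat v$ in the same way, and set $W(s)=\hat V(s,T)$. Then $V_t=F_{ss}\le V/t$ and $\hat V_t=\hat F_{ss}\le\hat V/t$.

The function $v(\cdot,0)$ is integrable on the cylinder. So there is $R_0\in(0,\pi)$ such that every disc of radius $R_0$ in the $(s,\theta)$-plane has initial area at most $\pi T/2$. We apply Theorem \ref{thm:smooth} with $\delta=1$ in two ways: to $u$, on discs of radius $c|z|$ about $z$, and to the lift of $\hat v$ to the $(s,\theta)$-plane. For $t\ge T/4$ this gives
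\begin{equation}\label{eq:grad}
|\D^k\log u|\le C_k|z|^{-k},\qquad |\D\log v|\le C,\qquad|\D\log\hat v|\le C,
\end{equation}
where $v$ and $\hat v$ are differentiated in $(s,\theta)$. Consequently, for such $t$,
\begin{equation}\label{eq:ode}
v\asymp e^F,\qquad\hat v\asymp e^{\hat F},\qquad F_{ss}\le Ce^F,\qquad\hat F_{ss}\le Ce^{\hat F}.
\end{equation}

\subsection{The flow on the punctured plane}

\begin{lemma}\label{lem:outer}
\begin{compactenum}[(i)]
\item For $s'<s$ and $t\ge0$ we have $\hat Y(s,t)\le Y(s',0)+2t/(s-s')$. In particular $\hat Y\le2T$.
\item For $t\in[T/2,T]$ and $k\ge1$ we have
\[ \hat v\asymp W,\qquad|\D^k\log\hat v|\le C_kW^{k/2},\qquad|\partial_t\log\hat v|\le C . \]
In particular $|W'|\le CW^{3/2}$, $|W''|\le CW^2$, and $W^{-1/2}$ is Lipschitz.
\item As $s\to\infty$ we have $W\to0$ and
\[ W(s)\ge\frac{2T-o(1)}{s^2},\qquad \hat Y(s,T)\ge(1-o(1))\sqrt{2TW(s)} . \]
\end{compactenum}
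\end{lemma}
\begin{proof}
(i) Let $h$ be the conformal factor of the complete hyperbolic metric on the annulus $\{s'<s<s''\}$. Then $(2t+\eps)h$ solves \eqref{eq:lfd} and blows up at the boundary. By Kato's inequality, $\int(\hat v-(2t+\eps)h)_+$ is nonincreasing in $t$. Now let $\eps\to0$ and $s''\to\infty$, so that $h\to(s-s')^{-2}$.

(ii) Let $t\in[T/4,T]$. By \eqref{eq:ode} and completeness, $\hat F$ cannot decrease linearly towards either end of the cylinder. So Lemma \ref{lem:ode} gives $|\hat F_s|\le Ce^{\hat F/2}$. Equivalently, $\rho=e^{-\hat F/2}$ satisfies $|\rho_s|\le C_0$ for some $C_0$.

Next we compare two times $t,t'\in[T/4,T]$ at a point $s_0$. Put
\[ L=\frac{\rho(s_0,t)}{2C_0},\qquad L'=\frac{\rho(s_0,t')}{2C_0},\qquad \phi=\Bigl(1-\frac{|s-s_0|}L\Bigr)_+^2, \]
and let $I=\int\phi\hat V\,ds$, a function of time. Since $|\hat F_s|\le C\hat V^{1/2}$, the Cauchy--Schwarz inequality gives
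\[ |I'|=\Bigl|\int\phi'\hat F_s\Bigr|\le C\sqrt{I/L}. \]
The Lipschitz bound gives $I(t)\le C/L$, and hence $I(t')\le C/L$. If $L'\le L/2$, then it also gives $I(t')\ge c/L'$. In either case $L\le CL'$.

By symmetry $\hat v\asymp W$ for all $t\in[T/4,T]$. Moreover $\hat v\asymp W(s_0)$ when $|s-s_0|\le cW(s_0)^{-1/2}$. Lemma \ref{lem:reg} gives the bounds on $\D^k\log\hat v$, and \eqref{eq:lfd} then bounds $\partial_t\log\hat v$.

(iii) Since $W^{-1/2}$ is Lipschitz, $\sqrt{W(s)}\le C\int_s^\infty W$, which tends to $0$ by (i). By (ii), therefore, $\hat v(\cdot,T)=(1+o(1))W=(1+o(1))e^{\hat F}$ as $s\to\infty$. So at time $T$ we have $\hat F_{ss}\le(1+o(1))e^{\hat F}/T$. Completeness and Lemma \ref{lem:ode} now give $\limsup_{s\to\infty}\rho_s(s,T)\le(2T)^{-1/2}$. Both inequalities follow by integration.
\end{proof}

Put $\xi(s,t)=2(T-t)-\hat Y(s,t)$. For $t\in[T/2,T]$ we have $\hat F_s\to0$ uniformly as $s\to\infty$. Hence $\hat Y_t=-\hat F_s$, and
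\begin{equation}\label{eq:xi}
\xi_s=\hat V,\qquad\xi_t=-2+O(\sqrt W).
\end{equation}
For $t$ close to $T$, the function $\xi(\cdot,t)$ has a unique zero $\sigma(t)$, and $\sigma(t)\to\infty$ as $t\nearrow T$. In the notation of \eqref{eq:rw}, $r=e^\sigma$ and $w=\hat V(\sigma,t)$. Lemma \ref{lem:outer} and \eqref{eq:xi} give
\begin{equation}\label{eq:sigma}
w=(1+o(1))W(\sigma),\qquad\hat Y(\sigma,T)=(2+o(1))(T-t),\qquad\sigma'=\frac{2+o(1)}w .
\end{equation}
The last inequality of Lemma \ref{lem:outer} then yields
\begin{equation}\label{eq:wupper}
w\le(2+o(1))\frac{(T-t)^2}T .
\end{equation}

\subsection{Comparison of the two flows}

We measure the difference between the flows by
\[ \Phi(s,t)=\int_0^t(\hat F-F)\ge0,\qquad E=\hat Y-Y\ge0 . \]
Note that $\Phi_{ss}=\hat V-V\ge0$ and $A=E+\xi$. The inequality $\log x\le x-1$ gives
\begin{equation}\label{eq:Phi}
\Phi_t=\overline{\log(\hat v/v)}\le\frac{\Phi_{ss}}{\min_\theta v}.
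\end{equation}

\begin{lemma}\label{lem:far}
For each $t_1<T$ there is $C(t_1)$ such that $\Phi\le C(t_1)s^{-2}$ for $s\ge1$ and $t\le t_1$. Consequently $E=-\Phi_s$, and $E(s,t_1)=O(s^{-3})$ as $s\to\infty$.
\end{lemma}
\begin{proof}
Theorem \ref{thm:GT}(i) gives $v\ge c_1t/s^2$ for $s\ge1$ and $t\le t_1$. By Jensen's inequality and the bound $\hat Y\le2T$,
\[ \int_s^{s+1}\Phi_t\le\log\frac{2T(s+1)^2}{c_1t}. \]
So the convex function $\Phi(\cdot,t)$ grows sublinearly, and is therefore nonincreasing.

The flows $v$ and $\hat v$ are smooth up to $t=0$ and have the same initial value. Hence they agree to infinite order at $t=0$. Fix $N>6/c_1$ and choose $C_N$ with $\Phi(1,t)\le C_Nt^N$ for $t\le t_1$.

The function $b=C_Nt^Ns^{-2}+\eps s$ exceeds $\Phi$ at $t=0$, at $s=1$, and for large $s$. For $t>0$ it satisfies $b_t>s^2b_{ss}/(c_1t)$, whereas \eqref{eq:Phi} gives $\Phi_t\le s^2\Phi_{ss}/(c_1t)$. The maximum principle gives $\Phi\le b$, and we let $\eps\to0$. The remaining claims follow from convexity.
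\end{proof}

We next show that the two flows are comparable outside the circle $|z|=r(t)$.

\begin{lemma}\label{lem:lower}
There is $t_1<T$ such that $v\asymp W$ on $\Omega:=\{t_1\le t<T,\ s\ge\sigma(t)\}$.
\end{lemma}
\begin{proof}
Only the lower bound needs proof. Let $t\ge T/2$. If $F_s\ge Ce^{F/2}$ at some point, with $C$ large, then \eqref{eq:ode} and Lemma \ref{lem:ode} give $A\le Ce^F/F_s$ at that point. Since $e^F\le CW$, and $F_s\le C$ by \eqref{eq:grad}, we have everywhere
\begin{equation}\label{eq:slope}
F_s\le C\min\{1,W/A\}+C\sqrt W .
\end{equation}

Fix $t_2\in[T/2,T)$. Let $t>t_2$ be close to $T$, and let $s\ge\sigma(t)$. For $t'\in[t_2,t]$, \eqref{eq:xi} gives $A(s,t')\ge\xi(s,t')\ge t-t'$. Also $E_t=F_s-\hat F_s$ and $|\hat F_s|\le C\sqrt W$. Integrating \eqref{eq:slope} in time, we find
\[ E(s,t)\le E(s,t_2)+CW(1+|\log W|)+C(T-t_2)\sqrt W, \]
with $C$ independent of $t_2$. By Lemmas \ref{lem:outer}(iii) and \ref{lem:far}, the first two terms are $o(\sqrt W)$ as $s\to\infty$. Since $t_2$ is arbitrary,
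\begin{equation}\label{eq:small}
\sup_{s\ge\sigma(t)}\frac{E(s,t)}{\sqrt{W(s)}}\longrightarrow0\qquad\text{as }t\nearrow T .
\end{equation}

Now fix $s\ge\sigma(t)$, and abbreviate $E=E(s,t)$ and $W=W(s)$. We may assume that $E>0$, since otherwise $v=\hat v$ at $s$. Put $h=C_1E/W$, with $C_1$ a large constant. By \eqref{eq:small} we have $h\sqrt W\to0$. So for $t$ close to $T$ we have $\hat V\asymp W$ on $[s,s+h]$, with constants independent of $C_1$.

If $V<\frac12\hat V$ throughout this interval, then $E\ge chW=cC_1E$, which is false for large $C_1$. Hence $F(s',t)\ge\log W-C$ for some $s'\in[s,s+h]$. On $[s,s']$ we have $A\ge A(s,t)\ge E$, because $\xi(s,t)\ge0$. So \eqref{eq:slope} gives
\[ F(s,t)\ge F(s',t)-Ch\bigl(W/E+\sqrt W\bigr)\ge\log W-C . \qedhere \]
\end{proof}

After increasing $t_1$, we may assume that $\sigma$ is increasing on $[t_1,T)$, that $\sigma(t_1)\ge1$, and that $\xi_t\le-1$ on $\Omega$.

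\begin{prop}\label{prop:barrier}
On $\Omega$ we have $\Phi\le CW$. Consequently, for $(s,t)\in\Omega$ and $h>0$,
\begin{equation}\label{eq:E}
E(s+h,t)\le\frac{CW(s)}h,\qquad A(\sigma(t),t)\le Cw(t).
\end{equation}
\end{prop}
\begin{proof}
By Lemma \ref{lem:lower} and \eqref{eq:Phi} there is $C_2$ such that
\begin{equation}\label{eq:lin}
\Phi_t\le C_2\qquad\text{and}\qquad\Phi_t\le C_2\Phi_{ss}/W\qquad\text{on }\Omega .
\end{equation}
The function $X=\xi/W$ is nonnegative on $\Omega$ and vanishes on $s=\sigma(t)$. Lemma \ref{lem:outer} and \eqref{eq:xi} give
\[ X_t\le-1/W,\qquad|X_s|\le C(1+X\sqrt W),\qquad|X_{ss}|\le C(\sqrt W+XW). \]
For $\gamma>0$ let $\beta=W(1+e^{-\gamma X})$. Then $\beta_t\ge\gamma e^{-\gamma X}$, and
\begin{align*}
\frac{|\beta_{ss}|}W&\le C\Bigl(W+\gamma e^{-\gamma X}\bigl(\sqrt W+XW\bigr)+\gamma^2e^{-\gamma X}\bigl(1+X^2W\bigr)\Bigr)\\
&\le C_3\bigl(W+\gamma^2e^{-\gamma X}\bigr).
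\end{align*}
Here $C_3$ is independent of $\gamma$, because $xe^{-x}$ and $x^2e^{-x}$ are bounded for $x\ge0$ and $2\gamma\sqrt W\le\gamma^2+W$.

Choose $\gamma=1/(C_2C_3)$ and $N=C_2C_3+1$, and let $b=\Lambda e^{Nt}\beta+\eps$. Then $b_t>C_2b_{ss}/W$ on $\Omega$, and $b_t\ge\Lambda\gamma$ on $s=\sigma(t)$. By Lemmas \ref{lem:outer}(iii) and \ref{lem:far}, we can fix $\Lambda>C_2/\gamma$, independent of $\eps$, such that $\Phi<b$ on $\Omega$ at time $t_1$.

Suppose that $\Phi<b$ fails somewhere in $\Omega$. Since $\Phi\to0$ as $s\to\infty$, locally uniformly in $t<T$, there is a first time of contact. As $\sigma$ is increasing, $\Phi_t\ge b_t$ at the point of contact. If this point lies on $s=\sigma(t)$, we contradict the first inequality in \eqref{eq:lin}. Otherwise $\Phi_{ss}\le b_{ss}$ there, and we contradict the second. Letting $\eps\to0$ gives $\Phi\le CW$.

By convexity, $hE(s+h,t)\le\Phi(s,t)$, which proves the first bound in \eqref{eq:E}. For the second,
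\[ A(\sigma,t)=E(\sigma,t)\le E(\sigma+1,t)+\int_\sigma^{\sigma+1}\hat V\le Cw . \qedhere \]
\end{proof}

\subsection{Convergence to the cigar}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:cigar}}]
We have already seen that $r\to\infty$ and $w\to0$.

(i) By \eqref{eq:wupper} we have $w=o(T-t)$. So Lemma \ref{lem:outer} and \eqref{eq:xi} give, locally uniformly in $(x,\tau)\in\R^2$,
\begin{equation}\label{eq:slow}
\frac{\hat v(\sigma(t)+x,\theta,t+w\tau)}{w}\to1,\qquad\frac{\xi(\sigma(t)+x,t+w\tau)}w\to x-2\tau .
\end{equation}
Hence $r(t+w\tau)/r(t)\to e^{2\tau}$ and $w(t+w\tau)/w(t)\to1$, locally uniformly in $\tau$.

Let $t'=t-C_4w(t)$, where $C_4$ is a large constant. By \eqref{eq:E}, for $t$ close to $T$, the $g(t')$-area of $\Disc_{r(t')}$ is at most $2\pi(t-t')$. Also $r(t')\asymp r(t)$. Theorem \ref{thm:smooth}, applied from time $t'$, gives $|\D^k\log u(\cdot,t)|\le C_kr(t)^{-k}$ on $\Disc_{r(t')/2}$. Combining this with \eqref{eq:grad}, we obtain
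\begin{equation}\label{eq:global}
|\D^k\log u(z,t)|\le C_k\bigl(|z|+r(t)\bigr)^{-k}\qquad\text{on }\C .
\end{equation}

Write $U_t(\zeta,\tau)=r^2w^{-1}u(r\zeta,t+w\tau)$, which again solves \eqref{eq:lfd}. By \eqref{eq:slow}, \eqref{eq:global} and Lemma \ref{lem:lower}, on any compact subset of $\C\times\R$ and for $t$ close enough to $T$,
\begin{equation}\label{eq:U}
U_t\asymp(|\zeta|+e^{2\tau})^{-2},\qquad|\D^k\log U_t|\le C_k(|\zeta|+e^{2\tau})^{-k}.
\end{equation}
The constants do not depend on the compact set. So every sequence of times tending to $T$ has a subsequence along which $U_t$ converges smoothly locally to an eternal solution $U$ satisfying \eqref{eq:U} everywhere.

These bounds show that $U$ is complete, that its curvature is bounded, and that the circles about $0$ have bounded length. By Theorem \ref{thm:DS},
\[ U=\frac2{\beta\,(|\zeta-\zeta_0|^2+\alpha e^{2\beta\tau})} \]
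for some $\alpha,\beta>0$ and $\zeta_0\in\C$. Since $U(0,\tau)\asymp e^{-4\tau}$ for all $\tau\in\R$, we must have $\zeta_0=0$ and $\beta=2$.

To find $\alpha$, evaluate the identity $A-\xi=E$ at $(\sigma(t)+h,t)$, divide by $w$ and pass to the limit. By \eqref{eq:E} and \eqref{eq:slow},
\[ 0\le\tfrac12\log\bigl(1+e^{2h}/\alpha\bigr)-h\le C/h . \]
Letting $h\to\infty$ gives $\alpha=1$. The limit is thus independent of the sequence, and (i) follows.

(ii) Fix $h\ge2$. On $\{|z|\le e^hr\}$ the claim follows from (i) and \eqref{eq:slow}. Now let $s\ge\sigma(t)+h$. For $t$ close to $T$, \eqref{eq:E} gives $E(s-1,t)\le CW(s)/h$, and so
\[ \int_{s-1}^{s+1}\overline{(1-v/\hat v)}\le C/h . \]
The function $1-v/\hat v$ is nonnegative, and it is uniformly Lipschitz by \eqref{eq:grad}. Hence it is at most $Ch^{-1/3}$ on the circle in question. Since $h$ is arbitrary, (ii) follows.

(iii) On $\{|z|\le e^hr\}$, part (i) shows that $wK$ converges uniformly to $2/(1+|\zeta|^2)$. Now let $x=s-\sigma(t)\ge h$, and put $\varrho=\min\{x,cW(s)^{-1/2}\}$. By Lemma \ref{lem:lower} we have $v\asymp W(s)$ on the disc of radius $\varrho$ about $(s,\theta)$, at all times in $[t_1,t]$. So Lemma \ref{lem:reg} gives $|K|\le C/(\varrho^2W(s))$ at this point. If $\varrho=x$, then $W(s)\asymp w$. In either case,
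\[ w|K|\le Cw+Ch^{-2}, \]
and (iii) follows by letting first $t\nearrow T$ and then $h\to\infty$.
\end{proof}

\subsection{The rate of blow-up}

\begin{proof}[Proof of \textbf{Corollary \ref{cor:rate}}]
Part (i) follows from \eqref{eq:wupper} and Theorem \ref{thm:cigar}(iii).

The area condition in (ii) says that $Y(s,0)=o(1/s)$. Suppose that it holds. Lemma \ref{lem:outer}(i), with $s'=\eps s$ and $\eps$ arbitrarily small, gives $\hat Y(s,T)\le(2T+o(1))/s$. Hence $\sigma\le(T+o(1))/(T-t)$ by \eqref{eq:sigma}. Lemma \ref{lem:outer}(iii) then gives $w\ge(2-o(1))(T-t)^2/T$. Together with \eqref{eq:wupper}, this shows that $(T-t)^2K_{\max}\to T$.

For the remaining claims we estimate the initial area in terms of $\hat g(T)$. Let $\eps\in(0,\frac12]$ and $h=2(1-\eps)t/s^2$. By Lemma \ref{lem:outer} and \eqref{eq:chen}, we have $\hat v\ge h$ for all $t\in(0,T]$ once $s$ is large. For large $S$ put
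\[ \phi_S(s)=\sin\frac{\pi(s-S)}S,\qquad y_S(t)=S\int_S^{2S}\phi_S\,(\hat V-h)\,ds\ge0 . \]
The function $\psi=\hat F-\log h$ is nonnegative, and $(\hat V-h)_t\ge\psi_{ss}$. When we integrate by parts, the boundary terms have a favourable sign, so
\[ y_S'\ge-\frac{\pi^2}S\int_S^{2S}\phi_S\,\psi\,ds . \]
By Jensen's inequality, $\psi\le\log(1+a)\le\min\{a,\sqrt a\}$ on $[S,2S]$, where $a=4S^2(\hat V-h)/t$. With $\kappa=4\pi^2$ it follows that $y_S'\ge-\kappa\min\{y_S/t,\sqrt{y_S/t}\}$. We use the second bound on $[0,\eta]$ and the first on $[\eta,T]$, and obtain
\begin{equation}\label{eq:back}
\sqrt{y_S(0)}\le(T/\eta)^{\kappa/2}\sqrt{y_S(T)}+\kappa\sqrt\eta\qquad\text{for all }\eta\in(0,T].
\end{equation}

Suppose now that $(T-t)^2K_{\max}\to T$. Then $w=(2+o(1))(T-t)^2/T$, and integrating the formula for $\sigma'$ in \eqref{eq:sigma} gives $\sigma=(T+o(1))/(T-t)$. Hence $s^2W(s)\to2T$, and so $\limsup_{S\to\infty}y_S(T)\le2\eps T$. The number $y_S(0)$ does not depend on $\eps$. Letting $S\to\infty$, then $\eps\to0$, and then $\eta\to0$ in \eqref{eq:back}, we find that $y_S(0)\to0$. Thus
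\[ \int_{5S/4}^{7S/4}V(s,0)\,ds=o(1/S), \]
and summing over a geometric sequence gives $Y(s,0)=o(1/s)$. This proves (ii).

For (iii), let $t_j=(1-2^{-j-4})T$ for $j\ge1$. Choose $S_j\ge4^j+j\int_0^{t_j}\omega$ with $S_{j+1}>2S_j$. Then choose a rotationally symmetric $g_0$ of area $4\pi T$ such that
\[ \int_{S_j}^{2S_j}\phi_{S_j}V(s,0)\,ds\ge2^{-j}T\qquad\text{for all }j\ge1 . \]
Since $y_S(T)\le S\hat Y(S,T)$, inequality \eqref{eq:back} with $\eta=T$ gives $\hat Y(S_j,T)\ge2^{-j-2}T$ for large $j$. By \eqref{eq:chen}, $\hat Y(S_j,t_j)\ge2^{-j-3}T=2(T-t_j)$, which means that $\sigma(t_j)\ge S_j$.

On the other hand, $\sigma'=(1+o(1))K_{\max}$. If $K_{\max}/\omega$ were bounded near $T$, we would have $\sigma(t_j)\le C+C\int_0^{t_j}\omega$, contrary to the choice of $S_j$.
\end{proof}

\section{Uniformisation}\label{sect:conv}

\subsection{The hyperbolic case}

\begin{proof}[Proof of \textbf{Theorem \ref{thm:main}(ii)}]
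We lift to the unit disc and write $g(t)=(2t+f)H$. Then $f\ge0$ by Theorem \ref{thm:GT}(ii), and the flow equation becomes
\begin{equation}\label{eq:f}
f_t=\Delta_H\log\Bigl(1+\frac f{2t}\Bigr).
\end{equation}

Assume (a). Any point can be moved to the origin by an isometry of $H$, and $\Disc_{1/3}$ lies in the hyperbolic unit ball about $0$. So Theorem \ref{thm:TY} gives a time $t_0$ with $g(t_0)\le CH$ everywhere. By Theorem \ref{thm:GT}(ii), $0\le f\le C$ for all $t\ge t_0$. In the variable $\tau=\frac12\log t$, equation \eqref{eq:f} reads
\[ f_\tau=\operatorname{div}_H\Bigl(\frac{\nabla f}{1+\frac12e^{-2\tau}f}\Bigr). \]
For $t\ge t_0$ this equation is uniformly parabolic, and its coefficient has bounded derivatives of all orders in $(\tau,f)$. Interior estimates \cite[Theorems V.1.1 and IV.10.1]{LSU68} on unit balls bound each $C^k$ norm of $f$, uniformly for $t\ge2t_0$. Since $\frac1{2t}g(t)-H=\frac f{2t}H$, this proves (c).

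Clearly (c) implies (b). Finally, assume (b), so that $f(\cdot,t_0)$ is bounded for some $t_0>0$. Let $\phi\ge0$ be the first Dirichlet eigenfunction of a hyperbolic ball $B$ of radius $2$, normalised to have maximum $1$, and let $\Lambda$ be its eigenvalue. Put $y(t)=\int_B\phi f\,d\mu_H$. By \eqref{eq:f}, Green's formula and the inequality $\log(1+a)\le\sqrt a$,
\[ y'\ge-\Lambda\int_B\phi\log\Bigl(1+\frac f{2t}\Bigr)d\mu_H\ge-C\sqrt{y/t}. \]
Hence $\sqrt{y(0)}\le\sqrt{y(t_0)}+C\sqrt{t_0}$, and the right-hand side is bounded independently of $B$. As $g_0=f(\cdot,0)H$, this proves (a).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

If the universal cover of $\Mf$ is the sphere or the disc, then the convergence is Theorem \ref{thm:known}. Part (ii) has just been proved. It remains to treat the case that the universal cover is $\C$.

The deck transformations are maps $z\mapsto az+b$ or $z\mapsto a\bar z+b$. Apart from the identity they have no fixed points, so $|a|=1$. Hence $|\dz|^2$ descends to a complete flat metric $g_\infty$ on $\Mf$. The lifted flow $u|\dz|^2$ is instantaneously complete, and it suffices to show that $\D^k\log u\to0$ locally uniformly for each $k\ge1$.

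If $T<\infty$, then $\Mf$ is a plane of finite area, and the claim follows from \eqref{eq:global} because $r(t)\to\infty$.

If $T=\infty$, then the lift of $g_0$ has infinite area. So $R(t)$ is well defined and tends to infinity. For $|z|\le\frac12R(t)$, the disc of radius $\frac12R(t)$ about $z$ has initial area at most $2\pi t$. Theorem \ref{thm:smooth} with $\delta=1$ gives $|\D^k\log u(z,t)|\le C_kR(t)^{-k}$, as required. \qed

\appendix
\section{Supporting results}

We use two barriers from the existence theory.

\begin{thm}{\rm(Giesen--Topping \cite[Theorem 3.2 and Lemma 2.1]{GT11}.)}\label{thm:GT}
Let $(g(t))_{t\in[0,t_1]}$ be an instantaneously complete Ricci flow.
\begin{compactenum}[(i)]
\item If $g=u|\dz|^2$ on $\C$, then there is $c>0$ such that $u\ge ct/(|z|\log|z|)^2$ for $|z|\ge2$ and $t\in(0,t_1]$.
\item If $g$ is conformal to a complete metric $H$ of curvature $-1$, then $g(t)\ge2tH$. If in addition $g(0)\le\Lambda H$, then $g(t)\le(2t+\Lambda)H$.
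\end{compactenum}
\end{thm}

The next estimate is purely local. We state it in rescaled form.

\begin{thm}{\rm(Topping--Yin \cite[Theorem 1.1]{TY17}.)}\label{thm:TY}
Let $u>0$ be a smooth solution of \eqref{eq:lfd} on $\Disc_R(a)\times[0,T)$, and let $\delta>0$. If $t\in(0,T)$ and $(1+\delta)\int_{\Disc_R(a)}u(\cdot,0)\le4\pi t$, then $u(\cdot,t)\le C(\delta)\,t/R^2$ on $\Disc_{R/2}(a)$.
\end{thm}

A metric on $\C$ has \emph{finite width} if the level curves of some proper function $\C\to[0,\infty)$ have uniformly bounded length.

\begin{thm}{\rm(Daskalopoulos--Sesum \cite[Theorem 1.1]{DS06}.)}\label{thm:DS}
Let $U>0$ be a smooth solution of \eqref{eq:lfd} on $\C\times\R$. Suppose that at each time the metric $U|\dz|^2$ is complete, has bounded curvature and has finite width. Then
\[ U(z,t)=\frac2{\beta\,(|z-z_0|^2+\alpha e^{2\beta t})} \]
for some $z_0\in\C$ and $\alpha,\beta>0$.
\end{thm}

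We finish with two elementary lemmas.

\begin{lemma}\label{lem:reg}
Suppose that $u$ solves \eqref{eq:lfd} and satisfies $\Lambda^{-1}\le u/\lambda\le\Lambda$ on $\Disc_\varrho(a)\times[t-\eta\lambda\varrho^2,t]$, where $\lambda,\eta>0$. Then
\[ |\D^k\log u(\cdot,t)|\le C(k,\eta,\Lambda)\,\varrho^{-k}\qquad\text{on }\Disc_{\varrho/2}(a),\text{ for all }k\ge1 . \]
\end{lemma}
\begin{proof}
By scaling we may take $\lambda=\varrho=1$. The equation $u_t=\operatorname{div}(\D u/u)$ is then uniformly parabolic, and the H\"older and Schauder estimates \cite[Theorems V.1.1 and IV.10.1]{LSU68} apply.
\end{proof}

\begin{lemma}\label{lem:ode}
Let $F$ be a smooth function and let $b>0$. Suppose that
\[ q^2:=F'(s_1)^2-2be^{F(s_1)}>0,\qquad q>0, \]
and let $J$ be the half-line from $s_1$ in the direction in which $F$ initially decreases. If $F''\le be^F$ on $J$, then $F(s)\le F(s_1)-q|s-s_1|$ on $J$.
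\end{lemma}
\begin{proof}
By reflection we may assume that $F'(s_1)<0$. As long as $F'<0$, we have $(F'^2-2be^F)'=2F'(F''-be^F)\ge0$, and so $F'\le-q$. This inequality therefore holds on all of $J$.
\end{proof}

\end{document}
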